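\documentclass[10pt]{amsart}
\usepackage[margin=1.03in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cC}{\mathcal C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{Theorem}{Theorem}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}
\numberwithin{Theorem}{section}

\begin{document}

\title{Pairs of bounded virtual area and the Weyl remainder of a polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet and Neumann eigenvalues of every Euclidean polygon satisfy the two-term Weyl law with remainder $O(\lambda^{2/3}\log\lambda)$, where $\lambda$ is the frequency. Nothing is assumed about the angles, and the same remainder holds on every closed oriented flat surface with cone points. Up to the logarithm, this extends Sierpi\'nski's bound in the Gauss circle problem from the square to all polygons. The geometric input concerns pairs of vectors with bounded cross product, which Athreya, Fairchild and Masur counted on translation surfaces. We show that on any flat cone surface the trajectories that form a pair of cross product at most $A$ with a cone point, or with a nearly parallel return, have measure $O(A)$, whatever their length.
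\end{abstract}
\maketitle

\section{Introduction}

\paragraph*{\bf Polygons and their eigenvalues} A \emph{polygon} is a bounded connected open set $P\subset\C$ whose boundary consists of finitely many disjoint simple closed polygonal curves. It need not be convex or simply connected. We write $|P|$ for its area and $|\partial P|$ for its perimeter. Let $N_D(P,\lambda)$ and $N_N(P,\lambda)$ count, with multiplicity, the Dirichlet and the Neumann eigenvalues of $-\Delta$ on $P$ that are at most $\lambda^2$.

\paragraph*{\bf Flat cone surfaces} A \emph{flat cone surface} is a closed connected oriented surface $S$ with a metric that is Euclidean outside a finite set $\Sigma$ and is a Euclidean cone near each point of $\Sigma$. The cone angles are arbitrary. Translation surfaces, boundaries of convex polyhedra and doubles of polygons are examples. Let $H$ be the nonnegative Friedrichs Laplacian of $S$, whose form domain is $H^1(S)$, and let $N(S,\lambda)$ count its eigenvalues in $[0,\lambda^2]$.

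\paragraph*{\bf Main theorem} For a square, estimating these counting functions is the Gauss circle problem, and Sierpi\'nski~\cite{Sierpinski} obtained the remainder $O(\lambda^{2/3})$ in 1906. The eigenvalues of a general polygon have no description by lattice points, and one can ask whether the exponent survives. It does.

\begin{Theorem}\label{thm:main}
For every polygon $P$, as $\lambda\to\infty$,
\begin{align*}
N_D(P,\lambda)&=\frac{|P|}{4\pi}\lambda^2-\frac{|\partial P|}{4\pi}\lambda+O\big(\lambda^{2/3}\log\lambda\big),\\
N_N(P,\lambda)&=\frac{|P|}{4\pi}\lambda^2+\frac{|\partial P|}{4\pi}\lambda+O\big(\lambda^{2/3}\log\lambda\big).
\end{align*}
For every flat cone surface $S$,
$$N(S,\lambda)=\frac{|S|}{4\pi}\lambda^2+O\big(\lambda^{2/3}\log\lambda\big).$$
\end{Theorem}

\begin{Cor}\label{cor:eigen}
Let $E_1\le E_2\le\cdots$ be the Dirichlet (upper sign) or Neumann (lower sign) eigenvalues of a polygon $P$. Then
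$$E_n=\frac{4\pi n}{|P|}\pm\frac{2\sqrt\pi\,|\partial P|}{|P|^{3/2}}\sqrt n+O\big(n^{1/3}\log n\big).$$
The gap $E_{n+1}-E_n$ and the multiplicity of $E_n$ are both $O(n^{1/3}\log n)$.
\end{Cor}

\begin{proof}
Evaluate Theorem~\ref{thm:main} at $\sqrt{E_n}$ and just below it. This bounds the multiplicity and gives $4\pi n=|P|E_n\mp|\partial P|\sqrt{E_n}+O(n^{1/3}\log n)$. Solving for $E_n$ gives the expansion, and the expansion bounds the gaps.
\end{proof}

\subsection{History and prior results} Weyl's conjecture predicts the perimeter term with remainder $o(\lambda)$. For smooth domains it was proved by Ivrii~\cite{Ivrii80} when the periodic billiard trajectories have measure zero, following work of Duistermaat--Guillemin~\cite{DG} on closed manifolds. For polygons, Bailey--Brownell~\cite{BB} proved the one-term law with remainder $O(\lambda)$. The two-term law with remainder $o(\lambda)$ is also known for polygons; see Safarov--Vassiliev~\cite{SV} and the references there. Much more is known after smoothing the counting function, for instance for Riesz means~\cite{FL}.

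\paragraph*{\bf Quantitative remainders} Good explicit exponents are classical when variables can be separated. Kuznetsov--Fedosov~\cite{KF} obtained $2/3$ for the disc, and exponential sums give exponents below $2/3$ for the square~\cite{Huxley}. Without such structure, B\'erard~\cite{Berard} and Canzani--Galkowski~\cite{CG} gain a logarithm on large classes of smooth manifolds. Volovoy~\cite{Volovoy} and Ivrii (see~\cite{Ivrii16}) developed a general method that turns polynomial control of the flow into a remainder $O(\lambda^{1-\kappa})$ for some $\kappa>0$. To our knowledge, no explicit exponent below $1$ has been obtained for general polygons, or for the smaller class of rational polygons.

\paragraph*{\bf What is not proved} We do not know whether the logarithm in Theorem~\ref{thm:main} can be removed, and we do not claim that $2/3$ is optimal. By Hardy's theorem~\cite{Hardy}, no exponent below $1/2$ is possible for the square.

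\subsection{Pairs of bounded virtual area} The \emph{virtual area} of $z,w\in\C$ is $|z\wedge w|=|\im(\bar zw)|$. Athreya--Fairchild--Masur~\cite{AFM} proved quadratic asymptotics, on almost every translation surface, for pairs of saddle connections of virtual area at most $A$. See~\cite{Bonnafoux,BF} for further developments. Building on Eskin--Masur~\cite{EM}, they attach to a vector $z$ of length $T$ the thin parallelogram of its possible partners $w$. The matrix $g_t=\operatorname{diag}(e^t,e^{-t})$ with $e^t=T$ identifies a rotated copy of this parallelogram with a set that does not depend on $T$. Each pair then accounts for an arc of directions of length comparable to $T^{-2}$, and the count becomes an integral over a circle.

Our argument involves similar parallelograms and a similar exchange of pairs for arcs. In~\cite{AFM} the integral over the circle is evaluated by an ergodic theorem for $SL(2,\R)$. That group does not act on irrational polygons. We need only an upper bound, however, and we obtain it by choosing the arcs to be disjoint.

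\subsection{Strategy of proof} We write the counting function as an integral over Gaussian wave packets, as in C\'ordoba--Fefferman~\cite{CF}. If the packets along a trajectory evolve as they would in the plane up to time $T$, a Tauberian argument determines their contribution with error $O(\lambda/T)$. The time $T$ is allowed to vary with the trajectory. This device goes back to Seeley~\cite{Seeley}, and it is central to the geodesic beams of~\cite{CG}.

\paragraph*{\bf Renormalization} A packet of frequency $\lambda$ and width $\rho$ keeps its shape for a time of about $\lambda\rho^2$. In time $T$ it sweeps out one of the parallelograms above, with $A\approx\rho T$. It can be distinguished from a planar packet only if this parallelogram contains a cone point or a nearly parallel copy of the starting point. Theorem~\ref{thm:pairs} says that this happens with probability $O(A)$, uniformly in $T$. So each dyadic range of times costs $(\lambda/T)\cdot\rho T=\lambda\rho$, and stopping at time $\lambda\rho^2$ costs $\rho^{-2}$. The two costs balance at $\rho=\lambda^{-1/3}$.

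\paragraph*{\bf Returns} The returns are the delicate part. On a translation surface they come from cylinders, and Masur's quadratic bound~\cite{Masur} controls them. On a general surface a return can involve a tiny nonzero rotation, and Katok's subexponential bound for saddle connections~\cite{Katok} is too weak for us. We slide a returning trajectory sideways until it meets a cone point, and find there a gap in the set of saddle connection directions. The total length of the gaps is bounded, however many of them there are.

\subsection{Organization of the paper} In \S\ref{sec:cyl} we show the gap argument in the simple case of cylinders. In \S\ref{sec:tools} we collect two Tauberian estimates and a Siegel--Veech formula. In \S\ref{sec:packets} we construct the packets, state Theorem~\ref{thm:pairs} and Proposition~\ref{prop:compare}, and deduce Theorem~\ref{thm:main} from them. Proposition~\ref{prop:compare} is proved in \S\ref{sec:errors}, and Theorem~\ref{thm:pairs} in \S\ref{sec:upper}.

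\section{Cylinders}\label{sec:cyl}

\subsection{Directions and gaps} Assume that $\Sigma\neq\emptyset$. We allow it to contain marked points of angle $2\pi$. Let $\cC$ be the disjoint union of the circles of directions at the points of $\Sigma$. Its total length $\alpha$ is the sum of the cone angles. A \emph{saddle connection} is a geodesic segment that meets $\Sigma$ exactly in its endpoints. Let $Z(T)\subset\cC$ be the finite set of initial directions of saddle connections of length at most $T$. A \emph{gap} of $Z(T)$ is a component of $\cC\setminus Z(T)$ lying on a circle that meets $Z(T)$. For every $T$,
\begin{equation}\label{eq:gaps}
\sum_{I\text{ a gap of }Z(T)}|I|\le\alpha .
\end{equation}

\subsection{A weighted count} The following elementary observation is not used later, and we claim no novelty for it. It is the model for \S\ref{sec:upper}.

\begin{Prop}
If $T\ge2\operatorname{diam}S$, the areas of the maximal cylinders in $S\setminus\Sigma$ of circumference at most $T$ add up to at most $\alpha T^2$.
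\end{Prop}

\begin{proof}
Such a cylinder has height $y\le T$. Choose a saddle connection on its boundary, oriented so that the cylinder is on its right, and let $\varphi\in Z(T)$ be its initial direction. For $0<\vartheta<y/T$, the ray in direction $\varphi-\vartheta$ stays inside the cylinder for time $T$. So $\varphi$ is the upper endpoint of a gap of length at least $y/T$. Different cylinders give different gaps. By \eqref{eq:gaps} the heights add up to at most $\alpha T$.
\end{proof}

\section{Tauberian estimates and a Siegel--Veech formula}\label{sec:tools}

\subsection{Notation} From now on $S$ is fixed, and constants may depend on it.

\paragraph*{\bf Doubling} Suppose that $S$ is the double of a polygon $P$. Let $J$ be the isometry exchanging the two copies of $P$, acting on functions by composition. Let $\Gamma=\partial P$ be its fixed set, and put $b(y)=\dist(y,\Gamma)$. The even and odd parts of $H^1(S)$ are $H^1(P)$ and $H^1_0(P)$. Hence the even and odd eigenfunctions of $H$ are the Neumann and Dirichlet eigenfunctions of $P$.

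Let $\Pi=\one_{[0,\lambda^2]}(H)$, with kernel $e(y,y')$, and let $K=1+\epsilon J$ with $\epsilon\in\{0,1,-1\}$. If $S$ is not given as a double, we take $\epsilon=0$ and ignore all statements about $J$ and $\Gamma$. The trace of $\Pi K$ equals $N(S,\lambda)$, $2N_N(P,\lambda)$ or $2N_D(P,\lambda)$ in the three cases. So Theorem~\ref{thm:main} is the assertion
\begin{equation}\label{eq:goal}
\operatorname{tr}(\Pi K)=\frac{|S|}{4\pi}\lambda^2+\epsilon\frac{|\Gamma|}{2\pi}\lambda+O\big(\lambda^{2/3}\log\lambda\big).
\end{equation}
The planar projector $\Pi_0=\one_{[0,\lambda^2]}(-\Delta)$ has kernel $e_0(|q-q'|)$, where $e_0(d)=(2\pi)^{-2}\int_{|\zeta|\le\lambda}e^{id\re\zeta}\,d\zeta$. The usual Bessel bound and Fourier inversion give
\begin{equation}\label{eq:e0}
e_0(0)=\frac{\lambda^2}{4\pi},\qquad |e_0(d)|\le\frac{C\lambda^2}{(1+\lambda|d|)^{3/2}},\qquad\int_\R e_0(2b)\,db=\frac{\lambda}{2\pi}.
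\end{equation}

\paragraph*{\bf Short loops and marked points} A sufficiently short geodesic loop that avoids the cone points lies in the conical neighborhood of one of them. If the cone angle is $\alpha'$, the loop winds $n\ge1$ times with $n\alpha'<\pi$, and its initial and final directions differ by $n\alpha'$. We can therefore fix $t_0,\beta_0>0$ such that these directions differ by more than $\beta_0$ for every geodesic loop shorter than $t_0$.

Having fixed $t_0$, we add finitely many marked points to $\Sigma$ so that $\Sigma$ is $J$-invariant and
\begin{equation}\label{eq:dense}
\dist(y,\Sigma)\le t_0/10\quad\text{for all }y\in S.
\end{equation}
This does not change $H$. By inspection of the cones, there is $c_0\in(0,1)$ such that for every $y\notin\Sigma$ the ball $B(y,c_0\dist(y,\Sigma))$ is a Euclidean disc that meets $\Gamma$ in at most one chord.

\paragraph*{\bf Developing maps and returns} Let $U$ be the unit tangent bundle of $S\setminus\Sigma$, with Liouville measure $dv=dx\,d\theta$. For $v\in U$ based at $x$, identify $T_xS$ with $\C$, preserving orientation, so that $v=1$. Let $D_v\subset\C$ be the set of $z$ such that the geodesic with initial vector $z$ avoids $\Sigma$ during the time interval $[0,1]$. This set is open and star-shaped, and the exponential map $\iota_v:D_v\to S\setminus\Sigma$ is a local isometry. We will often use that two local isometries, defined near a connected set, agree near all of it once they agree near one of its points.

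A \emph{return} of $v$ is a point $z\in D_v\setminus\{0\}$ with $\iota_v(z)=x$. It determines a unique $\vartheta\in(-\pi,\pi]$ such that
$$\iota_v\circ h=\iota_v\ \text{ near }0,\qquad\text{where } h(q)=z+e^{i\vartheta}q.$$
We call $|\vartheta|$ the \emph{angle} of the return. It is the angle between the initial and final directions of the loop $\iota_v([0,z])$. Consequently
\begin{equation}\label{eq:short}
\text{every return $z$ of angle at most $\beta_0$ satisfies }|z|\ge t_0 .
\end{equation}

\subsection{Tauberian estimates} The next two lemmas are standard.

\begin{lemma}\label{lem:tauber}
Let $\mu,\nu$ be finite positive measures on $\R$ such that $\left|\int e^{-isu}\,d(\mu-\nu)(u)\right|\le\eta$ for $|s|\le\tau$. Then for every compact interval $I$,
$$|\mu(I)-\nu(I)|\le C\int\big(1+\tau\dist(u,\partial I)\big)^{-2}\,d\nu(u)+C(1+\tau|I|)\eta .$$
\end{lemma}

\begin{proof}
The Beurling--Selberg construction~\cite{Vaaler} gives continuous integrable functions $F^-\le\one_I\le F^+$ whose Fourier transforms are supported in $[-\tau,\tau]$, with $F^+(u)-F^-(u)\le C(1+\tau\dist(u,\partial I))^{-2}$. By Fourier inversion, $|\int F^\pm\,d(\mu-\nu)|\le\tau\|F^\pm\|_1\eta\le C(1+\tau|I|)\eta$. Now integrate $F^-\le\one_I\le F^+$ against $\mu$ and against $\nu$.
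\end{proof}

\begin{lemma}\label{lem:local}
For $\lambda\ge1$ and $y\in S\setminus\Sigma$,
$$\Big|e(y,y)-\frac{\lambda^2}{4\pi}\Big|\le\frac{C\lambda}{\dist(y,\Sigma)},\qquad |e(y,Jy)|\le\frac{C\lambda}{\dist(y,\Sigma)}+\frac{C\lambda^2}{(1+\lambda b(y))^{3/2}}.$$
\end{lemma}

\begin{proof}
Put $R=c_0\dist(y,\Sigma)$. The surface $S$ is bi-Lipschitz to a smooth closed surface, so it satisfies a Nash inequality, and its heat kernel is $O(1/t)$ for $t\le1$~\cite{Davies}. Taking $t=\lambda^{-2}$ and using Cauchy--Schwarz gives $|e(y,y')|\le C\lambda^2$ everywhere. This settles the case $\lambda R<1$.

Let $\lambda R\ge1$. If $F$ is an even Schwartz function whose Fourier transform is supported in $(-R,R)$, then by finite propagation speed the kernel $F(\sqrt H)(y,\cdot)$ is supported in $B(y,R)$ and equals the planar kernel there. Fix an even Schwartz function $\chi\ge0$ with $\chi(0)>0$, $\int\chi=1$, and Fourier transform supported in $(-1,1)$. Let $\phi_j$ be an orthonormal basis of eigenfunctions, with eigenvalues $\lambda_j^2$. The choice $F(u)=\chi(R(u-\sigma))+\chi(R(u+\sigma))$ gives
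$$\sum_j\chi(R(\lambda_j-\sigma))|\phi_j(y)|^2\le C(\sigma+R^{-1})/R\qquad(\sigma\ge0).$$
Summing over values of $\sigma$ spaced by a small multiple of $1/R$, we obtain
\begin{equation}\label{eq:cluster}
\sum_j(1+R|\lambda_j-\lambda|)^{-4}|\phi_j(y)|^2\le C\lambda/R .
\end{equation}
The same holds at $Jy$.

Now let $F$ be the convolution of $\one_{[-\lambda,\lambda]}$ with $R\chi(R\,\cdot)$. For $u\ge0$ it differs from $\one_{[0,\lambda]}(u)$ by $O((1+R|u-\lambda|)^{-4})$. By \eqref{eq:cluster} and Cauchy--Schwarz, $e(y,y')=F(\sqrt H)(y,y')+O(\lambda/R)$ for $y'\in\{y,Jy\}$. Likewise, the planar kernel of $F(\sqrt{-\Delta})$ is $e_0+O(\lambda/R)$. The lemma follows from \eqref{eq:e0} and $\dist(y,Jy)=2b(y)$.
\end{proof}

\subsection{A Siegel--Veech formula} For $v\in U$ based at $x$, let $\mathcal S(v)$ be the set of geodesic segments $\gamma$ that start at $x$ and meet $\Sigma$ exactly in their final point. Let $z_\gamma\in\C$ be the holonomy of $\gamma$ in the coordinates of $v$. Let $\varphi_\gamma\in\cC$ be the direction at the final point that points back along $\gamma$. The following substitute for the formula of Veech~\cite{Veech} holds on a single surface. Averages of this kind were computed for polygons by Gutkin--Rams~\cite{GR}.

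\begin{lemma}\label{lem:SV}
For every measurable $F\ge0$ on $\cC\times\C$,
$$\int_U\sum_{\gamma\in\mathcal S(v)}F(\varphi_\gamma,z_\gamma)\,dv=\int_\C\int_\cC F(\varphi,z)\,d\varphi\,dz .$$
\end{lemma}

\begin{proof}
The pair $(v,\gamma)$ is determined by $\varphi=\varphi_\gamma$, $\ell=|z_\gamma|$ and $\arg z_\gamma$. Every such triple occurs, provided $\varphi$ is not one of the countably many directions of saddle connections. The area element at $x$ is $\ell\,d\ell\,d\varphi$. With $\gamma$ fixed, turning $v$ turns $z_\gamma$ at unit speed. Hence $dv=d\varphi\,dz$.
\end{proof}

\section{Fibered sets and wave packets}\label{sec:packets}

\subsection{Fibered sets} For $T,r>0$ put
$$Q(T,r)=\{w\in\C:\ |\re w|\le T,\ |\im w|\le r\}.$$
With $z=T$ and $A=rT$, this is $\{w:|z\wedge w|\le A,\ |\re w|\le|\re z|\}$. It is the fiber over $z$ of the fibered set of~\cite[\S4]{AFM}, turned through a right angle, and $Q(T,r)=g_{\log T}\,Q(1,A)$. We call $v\in U$ \emph{$(T,r)$-regular} if
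\begin{enumerate}
\item[(R1)] $Q(4T,100r)\subset D_v$, and
\item[(R2)] $v$ has no return in $Q(T,r)$ of angle at most $\min(\beta_0,r/T)$.
\end{enumerate}
Our geometric estimate depends on $T$ and $r$ only through the virtual area $A$.

\begin{Theorem}\label{thm:pairs}
Let $T>0$ and $0<r\le t_0/2$. The set of $v\in U$ that are not $(T,r)$-regular has measure at most $3000\,\alpha\,rT$.
\end{Theorem}

\subsection{Wave packets}

\paragraph*{\bf Scales} Let $\lambda$ be large, and let $B$ be a large absolute constant, to be fixed in \S\ref{sec:errors}. Set
\begin{equation}\label{eq:scales}
\rho=\lambda^{-1/3},\qquad M=\sqrt{B\log\lambda},\qquad\delta=\frac\rho M,\qquad T_*=\lambda\delta^2,\qquad r=\frac{20\rho}{c_0}.
\end{equation}
If $\dist(y,\Sigma)\ge r$, then $B(y,20\rho)$ is a Euclidean disc that meets $\Gamma$ in at most one chord.

Let $S_0=\{x:\dist(x,\Sigma)>200r\}$, and let $U_0\subset U$ be the set of vectors based in $S_0$. For $v\in U_0$, let $T(v)$ be the largest $T\in\{T_*,T_*/2,T_*/4,\dots\}$ for which $v$ is $(T,r)$-regular. By \eqref{eq:short} and the definition of $S_0$, every $T\le20r$ has this property. Hence $T(v)\ge10r$.

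\paragraph*{\bf The packets} Fix a smooth radial function $\omega:\C\to[0,1]$ that is supported in $\{|q|<1\}$ and equals $1$ on $\{|q|\le1/2\}$. For $k\ge0$ define
$$a(q)=c\,\delta^{-1}e^{-|q|^2/(2\delta^2)}\omega(q/\rho),\qquad u_k(q)=e^{ik\re q}a(q).$$
Here $c$ is chosen so that $\|a\|_2=1$, and it is bounded above and below. The functions $q\mapsto\delta a(\delta q)$ form a bounded family in the Schwartz space. For $v\in U_0$ based at $x$, let $\psi_{v,k}$ be the function supported in $B(x,\rho)$ with $\psi_{v,k}\circ\iota_v=u_k$ on $B(0,\rho)$.

\paragraph*{\bf The planar model} If $b(x)\le2\rho$, let $J_0$ be the reflection of $T_xS$ in the line that corresponds to the chord $\Gamma\cap B(x,20\rho)$. Then $J\circ\iota_v=\iota_v\circ J_0$ on $B(0,10\rho)$, and we let $J_0$ act on functions by composition. If $b(x)>2\rho$, let $J_0$ be the zero operator. In this case $\psi_{v,k}$ and $J\psi_{v,k}$ are supported in different copies of $P$. Put $K_0=1+\epsilon J_0$. In both cases
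\begin{equation}\label{eq:mass}
\ip{\psi_{v,k}}{K\psi_{v,k}}=\ip{u_k}{K_0u_k}.
\end{equation}

\begin{Prop}\label{prop:compare}
For all large $\lambda$ and all $v\in U_0$,
$$\int_0^\infty\big|\ip{\Pi\psi_{v,k}}{K\psi_{v,k}}-\ip{\Pi_0u_k}{K_0u_k}\big|\,k\,dk\le\frac{C\lambda}{T(v)}.$$
\end{Prop}

\subsection{Deducing the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:pairs} and Proposition~\ref{prop:compare}]
Put $E(y)=e(y,y)+\epsilon e(y,Jy)$, so that $\operatorname{tr}(\Pi K)=\int_SE$.

\medskip\noindent\textbf{Summing over times.} If $T(v)=T<T_*$, then $v$ is not $(2T,r)$-regular. There are $O(\log\lambda)$ possible values of $T(v)$. By Theorem~\ref{thm:pairs} and \eqref{eq:scales},
\begin{equation}\label{eq:times}
\int_{U_0}\frac{\lambda}{T(v)}\,dv\le C\Big(\frac\lambda{T_*}+\lambda r\log\lambda\Big)=O\big(\lambda^{2/3}\log\lambda\big).
\end{equation}

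\noindent\textbf{Integrating over packets.} Let $\mathcal K$ be an operator on the plane with a smooth compactly supported kernel, and let $f_\xi(q)=e^{i\xi\cdot q}$. Fourier inversion gives $(2\pi)^{-2}\int\ip{\mathcal Kf_\xi}{f_\xi}\,d\xi=\int\mathcal K(q,q)\,dq$. Fix $x\in S_0$, and apply this on $T_xS$, with $\xi=kv$, to the operators $aK\Pi a$ and $aK_0\Pi_0a$. Note that $J_0$, as a map of $T_xS$, does not depend on $v$. Then integrate over $x\in S_0$. Proposition~\ref{prop:compare} and \eqref{eq:times} give
\begin{equation}\label{eq:bulk}
\int_SmE=\frac{|S_0|}{4\pi}\lambda^2+\epsilon\int_Sm_\Gamma(y)\,e_0(2b(y))\,dy+O\big(\lambda^{2/3}\log\lambda\big),
\end{equation}
where
$$m(y)=\int_{S_0}a(\dist(x,y))^2\,dx,\qquad m_\Gamma(y)=\int_{S_0\cap\{b\le2\rho\}}a(\dist(x,y))^2\,dx .$$
We have $0\le m_\Gamma\le m\le1$ and $\int m=|S_0|$. Also $m(y)=1$ if $\dist(y,\Sigma)>201r$.

\medskip\noindent\textbf{Near the cone points.} Let $V$ be a neighborhood of $\Sigma$ of radius $O(\rho)$. Each level set of $b$ meets $V$ in boundedly many segments and circular arcs, of total length $O(\rho)$. By the coarea formula,
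\begin{equation}\label{eq:V}
\int_V\Big(\frac{\lambda}{\dist(y,\Sigma)}+\frac{\lambda^2}{(1+\lambda b(y))^{3/2}}\Big)\,dy=O(\lambda\rho).
\end{equation}
Lemma~\ref{lem:local} therefore gives
\begin{equation}\label{eq:tips}
\int_S(1-m)E=\frac{|S|-|S_0|}{4\pi}\lambda^2+O(\lambda\rho).
\end{equation}

\noindent\textbf{The perimeter term.} Remove from $\Gamma$ the points within $C_1\rho$ of $\Sigma$. What is left has length $|\Gamma|-O(\rho)$. For a large constant $C_1$, the perpendicular strips of half-width $3\rho$ over it are disjoint Euclidean rectangles at distance more than $201r$ from $\Sigma$. Inside these strips $m_\Gamma=1$ wherever $b\le\rho$. The rest of the support of $m_\Gamma$ lies in a set $V$ as above. By \eqref{eq:e0} and \eqref{eq:V},
\begin{equation}\label{eq:perimeter}
\int_Sm_\Gamma(y)\,e_0(2b(y))\,dy=\frac{|\Gamma|}{2\pi}\lambda+O\big(\lambda\rho+\lambda^{1/2}\rho^{-1/2}\big).
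\end{equation}
Both $\lambda\rho$ and $\lambda^{1/2}\rho^{-1/2}$ equal $\lambda^{2/3}$. So \eqref{eq:bulk}, \eqref{eq:tips} and \eqref{eq:perimeter} together prove \eqref{eq:goal}.
\end{proof}

\section{Propagation and errors}\label{sec:errors}

In this section we prove Proposition~\ref{prop:compare}. Fix $v\in U_0$, based at $x$, and write
$$\iota=\iota_v,\qquad\psi=\psi_{v,k},\qquad T=T(v),\qquad\tau=T/3,\qquad\beta=\frac{\rho}{T_*}=\frac{M}{\lambda\delta}.$$
Note that $\tau\ge3r\ge60\rho$. For large $\lambda$ we have $\beta\le\min(\beta_0,r/T)$, so (R2) implies that
\begin{equation}\label{eq:noreturn}
\text{every return of $v$ in $Q(T,r)$ has angle greater than }\beta .
\end{equation}
For real $s$ with $|s|\le\tau$, condition (R1) gives $B(s,r)\subset D_v$. Hence $\dist(\iota(s),\Sigma)\ge r$, and
\begin{equation}\label{eq:inj}
\iota\text{ maps }B(s,20\rho)\text{ bijectively onto }B(\iota(s),20\rho).
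\end{equation}
We call a quantity \emph{negligible} if it is $O(\lambda^{C}e^{-M^2/40})$ with an absolute exponent $C$. Only finitely many such bounds occur below, and we fix $B$ so large that all of them are $O(\lambda^{-10})$.

\subsection{Main term: free motion} Assume until \S\ref{sec:conclude} that $\lambda/2\le k\le2\lambda$. Put
$$L=\frac{H-k^2}{2k},\qquad L_0=\frac{-\Delta-k^2}{2k},\qquad G_s(q)=\frac{c\,\delta}{\delta^2+is/k}\exp\Big(-\frac{|q|^2}{2(\delta^2+is/k)}\Big).$$
Then $\partial_sG_s=\frac{i}{2k}\Delta G_s$. It follows that $\tilde u_s(q)=e^{ik\re q}G_s(q-s)$ solves $i\partial_s\tilde u_s=L_0\tilde u_s$. Define the truncation
$$u_{k,s}(q)=\tilde u_s(q)\,\omega\big((q-s)/\rho\big),$$
so that $u_{k,0}=u_k$. For $|s|\le\tau$, let $\psi_s\in C_c^\infty(S\setminus\Sigma)$ be the function obtained by carrying $u_{k,s}$ to $B(\iota(s),\rho)$ by \eqref{eq:inj}.

\begin{lemma}\label{lem:free}
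For $|s|\le\tau$, the $L^2$ norms of $u_{k,s}-\tilde u_s$, of $e^{-isL_0}u_k-u_{k,s}$ and of $e^{-isL}\psi-\psi_s$ are negligible.
\end{lemma}

\begin{proof}
Since $|s|/k\le2\delta^2$, we have $|G_s(q)|\le C\delta^{-1}e^{-|q|^2/(10\delta^2)}$. On $|q|\ge\rho/2$ the exponential is at most $e^{-M^2/40}$. This proves the first claim. The function $(i\partial_s-L_0)u_{k,s}$ consists of terms in which the cutoff is differentiated. It is thus supported in $\rho/2\le|q-s|\le\rho$, and its norm is negligible. Since $\iota$ is a local isometry, $(i\partial_s-L)\psi_s$ has the same norm. The other two claims follow from Duhamel's formula.
\end{proof}

\subsection{Error terms: overlaps} We first show that packets pointing in different directions do not interact.

\begin{lemma}\label{lem:angle}
Let $h(q)=z+e^{i\vartheta}q$ or $h(q)=z+e^{i\vartheta}\bar q$, with $z\in\C$ and $\beta<|\vartheta|\le\pi$. Then $\ip{u_{k,s}}{u_k\circ h^{-1}}$ is negligible for $|s|\le\tau$.
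\end{lemma}

\begin{proof}
By Lemma~\ref{lem:free} we may replace the two functions by $\tilde u_s$ and $\tilde u_0\circ h^{-1}$. Their Fourier transforms have moduli $C\delta e^{-\delta^2|\zeta-k|^2/2}$ and $C\delta e^{-\delta^2|\zeta-ke^{i\vartheta}|^2/2}$. The inner product is therefore $O(\exp(-\delta^2k^2|1-e^{i\vartheta}|^2/4))$. Finally, $\delta k|1-e^{i\vartheta}|\ge M/\pi$ and $4\pi^2<40$.
\end{proof}

\begin{lemma}\label{lem:overlap}
For $|s|\le\tau$, the difference $\ip{\psi_s}{K\psi}-\ip{u_{k,s}}{K_0u_k}$ is negligible.
\end{lemma}

\begin{proof}
\textbf{Direct overlaps.} We compare $\ip{\psi_s}{\psi}$ with $\ip{u_{k,s}}{u_k}$. They are equal if $|s|\le2\rho$, by \eqref{eq:inj}. Let $|s|>2\rho$, so that the second one vanishes. The first one also vanishes unless $x=\iota(z)$ for some $z$ with $|z-s|\le2\rho$. In that case $z$ is a return in $Q(T,r)$. If $h$ is the isometry attached to it, then $\ip{\psi_s}{\psi}=\ip{u_{k,s}}{u_k\circ h^{-1}}$. This is negligible by \eqref{eq:noreturn} and Lemma~\ref{lem:angle}.

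\medskip\noindent\textbf{Mirror overlaps.} We compare $\ip{\psi_s}{J\psi}$ with $\ip{u_{k,s}}{J_0u_k}$. By \eqref{eq:inj} they are equal if
\begin{equation}\label{eq:localmirror}
b(x)\le2\rho\quad\text{and}\quad|s-J_0(0)|\le2\rho .
\end{equation}
Suppose that \eqref{eq:localmirror} fails, so that the second one vanishes. The first one also vanishes unless $Jx=\iota(z)$ for some $z$ with $|z-s|\le2\rho$. In that case, since $J$ reverses orientation,
\begin{equation}\label{eq:mirror}
J\circ\iota=\iota\circ h\ \text{ near }0,\qquad\text{where }h(q)=z+e^{i\vartheta}\bar q,\quad|\vartheta|\le\pi,
\end{equation}
and $\ip{\psi_s}{J\psi}=\ip{u_{k,s}}{u_k\circ h^{-1}}$. By Lemma~\ref{lem:angle}, it is enough to rule out $|\vartheta|\le\beta$.

Assume that $|\vartheta|\le\beta$. The map $h^2$ is the translation by $z'=z+e^{i\vartheta}\bar z$, and
$$|z'-2\re z|\le\beta|z|\le\beta T_*=\rho .$$
Hence $z'\in Q(2\tau+5\rho,\rho)\subset Q(T,r)$. The segment $[0,z]$ and its image $[z,z']$ under $h$ both lie in $D_v$, so \eqref{eq:mirror} holds near all of $[0,z]$. It follows that $\iota\circ h^2=J\circ\iota\circ h=\iota$ near $0$. If $z'$ were nonzero, it would be a return of angle $0$, against \eqref{eq:noreturn}. So $z'=0$.

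This gives $|\re z|\le\rho/2$, and so $|z|\le3\rho$. Also $h$ exchanges $0$ and $z$, so it fixes $z/2$. Thus $\iota(z/2)\in\Gamma$ and $b(x)\le2\rho$. Now $z$ and $J_0(0)$ are both preimages of $Jx$ in $B(0,20\rho)$, so they coincide. Then \eqref{eq:localmirror} holds, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:compare}}\label{sec:conclude} Write $\mathcal E(k)=|\ip{\Pi\psi}{K\psi}-\ip{\Pi_0u_k}{K_0u_k}|$.

\paragraph*{\bf Frequencies comparable to $\lambda$} Let $\lambda/2\le k\le2\lambda$. The operators $K$ and $K_0$ lie between $0$ and $2$, and they commute with $L$ and $L_0$ respectively. Therefore
$$\mu(Y)=\ip{\one_Y(L)\psi}{K\psi},\qquad\nu(Y)=\ip{\one_Y(L_0)u_k}{K_0u_k}$$
define positive measures on $\R$, and $\nu(Y)\le2\|\one_Y(L_0)u_k\|^2$. By Lemmas~\ref{lem:free} and~\ref{lem:overlap}, their Fourier transforms differ by $O(\lambda^{-10})$ on $[-\tau,\tau]$.

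Apply Lemma~\ref{lem:tauber} to the interval $I$ with endpoints $(\pm\lambda^2-k^2)/(2k)$. We have $|I|\le2\lambda$, $\one_I(L)=\Pi$ and $\one_I(L_0)=\Pi_0$. The symbol $(|\zeta|^2-k^2)/(2k)$ of $L_0$ is at distance at least $\big||\zeta|-\lambda\big|/4$ from $\partial I$. Hence
$$\mathcal E(k)\le C\int_\C\big(1+\tau\big||\zeta|-\lambda\big|\big)^{-2}\,|\hat a(\zeta-k)|^2\,d\zeta+O(\lambda^{-8}).$$
We have $|\hat a(\zeta)|^2\le C\delta^2(1+\delta|\zeta|)^{-4}$, and any circle meets a disc of radius $R$ in length at most $2\pi R$. So for every $\sigma>0$,
$$\int_{|\zeta|=\sigma}|\hat a(\zeta-k)|^2\,|d\zeta|\le C\delta\,(1+\delta|\sigma-k|)^{-2}.$$
The integral of the right side in $k$ is bounded. We conclude that
$$\int_{\lambda/2}^{2\lambda}\mathcal E(k)\,k\,dk\le C\lambda\int_0^\infty(1+\tau|\sigma-\lambda|)^{-2}\,d\sigma+O(1)\le\frac{C\lambda}{T}.$$

\paragraph*{\bf The remaining frequencies} For all $k\ge0$,
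$$\|(H-k^2)^{10}\psi\|=\|(-\Delta-k^2)^{10}u_k\|\le C\big(k\delta^{-1}+\delta^{-2}\big)^{10}.$$
If $k\ge2\lambda$, the spectral theorem shows that $\|\Pi\psi\|$ and $\|\Pi_0u_k\|$ are $O((k\delta)^{-10})$, and hence so is $\mathcal E(k)$. If $k\le\lambda/2$, it shows that $\|(1-\Pi)\psi\|$ and $\|(1-\Pi_0)u_k\|$ are $O((\lambda\delta)^{-10})$, and by \eqref{eq:mass} so is $\mathcal E(k)$. Since $\lambda\delta\ge\lambda^{1/2}$, these two ranges contribute $O(1)$ to the integral. As $T\le\lambda$, the proposition follows. \qed

\section{Upper bounds for pairs}\label{sec:upper}

It remains to prove Theorem~\ref{thm:pairs}. The main work is to handle the returns in a single dyadic range of lengths. Given $T>0$ and $0<r\le t_0/2$, let $W(T,r)$ be the set of $v\in U$ that satisfy (R1) and have a return $z$ of angle at most $\min(\beta_0,r/T)$ with
$$T/2<|\re z|\le T,\qquad|\im z|\le r .$$

\subsection{From returns to gaps}

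\begin{lemma}\label{lem:dyadic}
The measure of $W(T,r)$ is at most $640\,\alpha\,rT$.
\end{lemma}

\begin{proof}
Let $v\in W(T,r)$, with return $z$, and put $\iota=\iota_v$ and $t=|\re z|$. By \eqref{eq:short}, $T\ge t\ge t_0/2$.

\medskip\noindent\textbf{Sliding to a cone point.} Let $y$ be the supremum of the numbers $y'$ such that the rectangle $[-4T,4T]\times[-100r,y']$ lies in $D_v$. Since $D_v$ is open, (R1) gives $y>100r$. If $y>T$, then $D_v$ contains a disc of radius $T/2\ge t_0/4$. The image of its center is then at distance at least $t_0/4$ from $\Sigma$, which \eqref{eq:dense} forbids. Thus
\begin{equation}\label{eq:y}
100r<y\le T .
\end{equation}
The rectangle $\Omega=[-4T,4T]\times[-100r,y)$ lies in $D_v$, and its closure does not. So there is $\gamma\in\mathcal S(v)$ whose holonomy lies on the top side:
$$z_\gamma=p=s+iy,\qquad|s|\le4T .$$
The map $\iota$ is $1$-Lipschitz on the convex set $\Omega$. It therefore extends continuously to $p$, where its value is the endpoint $o\in\Sigma$ of $\gamma$.

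We treat the case $s\le0$. The case $s>0$ is its mirror image in the imaginary axis. Let $\varphi_0\in\cC$ be the direction at $o$ that corresponds to the positive real direction at $p$. This means that for $0<\vartheta\le\pi/2$, the segment of $\Omega$ leaving $p$ in direction $e^{-i\vartheta}$ is mapped to the ray from $o$ in direction $\varphi_0-\vartheta$. In particular
\begin{equation}\label{eq:phi}
\varphi_\gamma=\varphi_0+\arg(-p),\qquad\arg(-p)\in[-\pi/2,0).
\end{equation}

\noindent\textbf{An empty arc.} For $0<\vartheta\le y/(2T)$, the segment of length $2T$ leaving $p$ in direction $e^{-i\vartheta}$ lies in $\Omega$, apart from $p$ itself. Hence
\begin{equation}\label{eq:empty}
Z(2T)\cap\big[\varphi_0-y/(2T),\ \varphi_0\big)=\emptyset .
\end{equation}
The length of this arc is the virtual area $|T\wedge p|$ divided by $2T^2$.

\medskip\noindent\textbf{An approximate period.} Let $h_0(q)=z+e^{i\vartheta_0}q$ be the isometry attached to the return, so that $|\vartheta_0|\le r/T$. Both $0$ and $z$ are interior points of $\Omega$, and $\Omega\cap h_0^{-1}\Omega$ is convex. So $\iota\circ h_0=\iota$ on all of this set. Let $h=h_0$ if $\re z>0$, and $h=h_0^{-1}$ otherwise. In either case
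\begin{equation}\label{eq:period}
\iota(h(q))=\iota(q)\quad\text{whenever }q\in\Omega\text{ and }h(q)\in\Omega .
\end{equation}
For $|q|\le5T$ we also have, using \eqref{eq:y},
\begin{equation}\label{eq:shift}
|h(q)-q-t|\le|\vartheta_0|\,(|q|+|z|)+|\im z|\le8r .
\end{equation}

\noindent\textbf{A nearby saddle connection.} We claim that
\begin{equation}\label{eq:near}
Z(2T)\cap\big[\varphi_0-40r/T,\ \varphi_0+40r/T\big]\neq\emptyset .
\end{equation}
Suppose not. Consider the sector
$$X=\{q:\ 0<|q-p|\le2T,\ |\arg(q-p)|\le40r/T\}.$$
Send $q\in X$ to the point at distance $|q-p|$ along the ray from $o$ in direction $\varphi_0+\arg(q-p)$. By assumption these rays avoid $\Sigma$, so this defines a local isometry $\jmath:X\to S\setminus\Sigma$. The part of $X$ where $\im q<y$ lies in $\Omega$, and $\jmath=\iota$ there.

For $0\le u\le10r$ put $q_u=h(p-iu)$. Since $|p-iu|\le5T$, the bound \eqref{eq:shift} gives $|q_u-p-t|\le18r$. As $T/2<t\le T$ and $r<T/100$, it follows that $q_u\in X$. Thus $u\mapsto\jmath(q_u)$ is a geodesic in $S\setminus\Sigma$, defined on the closed interval $[0,10r]$.

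For $8r<u\le10r$, the bound \eqref{eq:shift} gives $\im q_u<y$. Then \eqref{eq:period} yields
$$\jmath(q_u)=\iota(q_u)=\iota(p-iu).$$
But $u\mapsto\iota(p-iu)$ is also a geodesic in $S\setminus\Sigma$ for $0<u\le10r$. The two geodesics therefore agree on $(0,10r]$. Letting $u\to0$ gives $\jmath(q_0)=o\in\Sigma$. This contradiction proves \eqref{eq:near}.

\medskip\noindent\textbf{Adding up the arcs.} By \eqref{eq:y} we have $y/(2T)>40r/T$. So \eqref{eq:empty} and \eqref{eq:near} show that $Z(2T)$ has a gap of length at least $y/(2T)$ whose upper endpoint lies in $[\varphi_0,\varphi_0+40r/T]$.

Now fix $p=s+iy$, and consider all the pairs $(v,\gamma)$ constructed above with $z_\gamma=p$. By \eqref{eq:phi}, their directions $\varphi_\gamma$ lie in a subset of $\cC$ of measure at most
$$\frac{40r}{T}\cdot\#\{\text{gaps }I\text{ of }Z(2T):\ 2T|I|\ge y\}.$$
The same bound holds when $s>0$, with lower endpoints of gaps in place of upper ones. We integrate over $|s|\le4T$ and $y>0$. By Lemma~\ref{lem:SV} and \eqref{eq:gaps}, the measure of $W(T,r)$ is at most
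\[
8T\cdot\frac{40r}{T}\cdot\sum_I2T|I|\le640\,\alpha\,rT.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pairs}} If (R1) fails for $v$, then some $\gamma\in\mathcal S(v)$ has $z_\gamma\in Q(4T,100r)$, because this rectangle is convex and contains $0$. The rectangle has area $1600\,rT$. By Lemma~\ref{lem:SV}, such $v$ form a set of measure at most $1600\,\alpha\,rT$.

Suppose that (R1) holds and that a return $z$ violates (R2). By \eqref{eq:short} we have $\re z\neq0$, so $2^{-j-1}T<|\re z|\le2^{-j}T$ for some $j\ge0$. Condition (R1) and the bound on the angle both remain true when $T$ is replaced by $2^{-j}T$. Hence $v\in W(2^{-j}T,r)$. By Lemma~\ref{lem:dyadic}, the union of these sets has measure at most $1280\,\alpha\,rT$. The sum of the two bounds is less than $3000\,\alpha\,rT$. This proves Theorem~\ref{thm:pairs} and completes the proof of Theorem~\ref{thm:main}. \qed

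\end{document}
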